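\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\one}{\mathbf 1}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\uEnd}{\underline{\mathrm{End}}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\pt}{\mathrm{pt}}

\begin{document}

\title[Hecke algebras and integral motives on nilpotent cones]
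{Weighted Hecke algebras and integral equivariant motives on graded nilpotent cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solleveld described the $G\times\C^\times$-equivariant derived category of the nilpotent cone, with complex coefficients, by means of graded Hecke algebras. We prove a global and integral form of his theorem, in which equivariant $K$-motives replace sheaves. It covers disconnected groups, cyclically graded Lie algebras and every value of the Hecke parameter. Only the orders of the component groups of the stabilizers are inverted.

The category is a direct sum of blocks, and each block is the perfect derived category of an algebra given by a closed formula. For the ordinary nilpotent cone these algebras contain affine Hecke algebras with unequal parameters, to which they are Morita equivalent away from finitely many roots of unity. The additive version of the proof extends Solleveld's theorem to all gradings.
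\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Kazhdan and Lusztig \cite{KaLu} realized affine Hecke algebras with one parameter in the equivariant $K$-theory of Steinberg varieties. Lusztig \cite{Lus2} reached unequal parameters with cuspidal local systems. For that he used cohomology and graded Hecke algebras, which describe an affine Hecke algebra only near one central character. Extending work of Rider and Russell \cite{Rid,RiRu}, Solleveld \cite{Sol} turned Lusztig's construction into an equivalence
\[
\mc D^b_{G\times\C^\times}(\mf g_N,\C)\;\simeq\;\bigoplus\nolimits_{[M,q\mc E]_G}\Perf\big(\mathbb H(G,M,q\mc E)\big). \tag{$*$}
\]
Here $G$ is a complex reductive group, possibly disconnected and assumed to be definable over a finite extension of $\Z$. Its nilpotent cone is $\mf g_N$, and the twisted graded Hecke algebras on the right carry the zero differential. The introduction of \cite{Sol} names a $K$-theoretic version with unequal parameters as the motivating problem.

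Eberhardt \cite{Ebe2} supplied a suitable category, that of reduced equivariant $K$-motives. For connected $G$ with simply connected derived group, he proved that the Springer object generates the perfect derived category of the equal parameter affine Hecke algebra, even over $\Z$.

We describe the whole category generated by the orbits, again with integral coefficients. Modulo a prime, the parameter $q$ of a $p$-adic group is a root of unity, so roots of unity must be included. There the Hecke algebras are too small, already for $GL_2$, and we determine the algebras that replace them. The proof is an induction through graded Lie algebras, and it yields the theorem for all of those.\\

\textbf{Main results}\\
Let $G$ be any complex reductive group, and let $(g,z)\in G\times\C^\times$ act on $\mf g$ by $z^{-2}\mathrm{Ad}(g)$. Fix a closed reductive subgroup $C\subset G\times\C^\times$ and put
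\[
H=Z_{G\times\C^\times}(C),\qquad \mf v=\mf g^C,\qquad \mf v_N=\mf v\cap\mf g_N .
\]
The setting of $(*)$ is $C=1$. Other choices give the nilpotent cones of symmetric spaces and of $\Z/m$-graded Lie algebras, and Vogan's varieties of Langlands parameters. Our coefficient ring is $k=\overline\Z[1/b]$, where $\overline\Z$ is the ring of algebraic integers and $b$ is a common multiple of the numbers $|\pi_0(Z_H(x))|$, $x\in\mf v_N$. For $G=GL_n$ and $C=1$ one can take $b=1$.

Let $\mc K^c_H(\mf v_N)$ be the category of constructible reduced $K$-motives with coefficients in $k$ (Section \ref{sec:motives}). A cuspidal datum $\mf s$ consists of a nilpotent element, a coset $S$ of a torus in its stabilizer, and a cuspidal representation of a finite group. It determines a nil-Hecke algebra $\mc N$, a finite set $\Xi$ of cocharacters, and explicit functions $n_\xi$ on $S$ for $\xi\in\Xi$. We call the matrix algebra
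\[
\mc B_{\mf s}=\bigoplus\nolimits_{\xi',\xi\in\Xi}\ \mc N\cap n_{\xi'}\,\mc N\,n_\xi^{-1}
\]
a weighted Hecke algebra. An induction procedure attaches an object $K_{\mf s,\xi}$ to each $\xi$.

\begin{thmintro}\label{thm:A}
(see Theorems \ref{thm:hom} and \ref{thm:gen})\\
The graded endomorphism algebra of $\bigoplus_{\xi\in\Xi}K_{\mf s,\xi}$ is concentrated in degree zero and is isomorphic to $\mc B_{\mf s}$. It is free over $k[z^{\pm1}]$.
\end{thmintro}

\begin{thmintro}\label{thm:B}
(see Theorem \ref{thm:main})\\
There is an equivalence of stable $\infty$-categories
\[
\mc K^c_H(\mf v_N)\;\simeq\;\bigoplus\nolimits_{\mf s}\Perf(\mc B_{\mf s}),
\]
where $\mf s$ runs through the $H$-conjugacy classes of cuspidal data.
\end{thmintro}

By base change, this holds over every algebraically closed field whose characteristic does not divide $b$, and at every value of $z$. The characteristic may divide the order of the Weyl group.

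\begin{thmintro}\label{thm:C}
(see Theorem \ref{thm:hecke})\\
Let $C=1$. One of the $K_{\mf s,\xi}$ is a parabolic induction, and its endomorphism algebra $\mc H_{\mf s}$ is generated by the functions on $S$, a twisted group algebra and Demazure--Lusztig operators. If $S$ is a torus, then $\mc H_{\mf s}$ is a twisted affine Hecke algebra, in general with unequal parameters. For some $m\geq1$, the algebras $\mc H_{\mf s}$ and $\mc B_{\mf s}$ become Morita equivalent after inverting $1-z^m$.
\end{thmintro}

Replacing tori by their Lie algebras turns $\mc B_{\mf s}$ into a graded complex algebra $\mathbb B_{\mf s}$.

\begin{thmintro}\label{thm:D}
(see Theorem \ref{thm:betti})\\
For all $G$ and $C$ there is a triangulated equivalence $\mc D^b_H(\mf v_N,\C)\simeq\bigoplus_{\mf s}\Perf(\mathbb B_{\mf s})$, where $\mf s$ runs through the classes of cuspidal data for which $S$ is a torus. For $C=1$ this gives $(*)$, without any assumption on a ring of definition.
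\end{thmintro}

For connected groups and sheaves in characteristic zero, the blocks in Theorem \ref{thm:D} were found by Lusztig \cite{Lus3} and Lusztig--Yun \cite{LuYu}. Liu \cite{Liu} related their Ext-algebras to degenerate double affine Hecke algebras. Our objects $K_{\mf s,\xi}$ are modelled on the spiral induction of \cite{LuYu}. For Voevodsky motives, the Springer block is treated in \cite{Ebe1,EbSt,Lan}. The description of a Hecke algebra by zeros and poles goes back to \cite{GKV}. Kato \cite{Kat} and Antor \cite{Ant} obtain unequal parameters in $K$-theory by another route, from representations other than $\mf g$.

The main difficulty is that cuspidality is a statement about complex cohomology, whereas we need certain integral motives to vanish. The question reduces to Chow motives $Q$ with zero complex cohomology. We show that $Q^\vee\otimes Q$ is a retract of an endomorphism object which is already known by induction, and this forces $Q=0$.\\

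\textbf{Outlook}\\
We prove nothing at the primes dividing $b$. Some restriction is needed for the stated decomposition, as the group $G=\Z/\ell\Z$ shows. We do not claim a modular version of Theorem \ref{thm:D}, since its formality step uses Hodge theory. Nor do we determine the exact set of exceptional roots of unity in Theorem \ref{thm:C}. It would be interesting to compare the $K_{\mf s,\xi}$ with the coherent sheaves on stacks of Langlands parameters studied in \cite{BMK,HSX}.\\

\textbf{Structure of the paper}\\
Section \ref{sec:algebras} defines the algebras. Section \ref{sec:motives} constructs them geometrically, assuming the vanishing mentioned above. Section \ref{sec:description} proves that vanishing together with a generation statement, and then derives Theorems \ref{thm:B}, \ref{thm:C} and \ref{thm:D}.

\section{Weighted Hecke algebras}\label{sec:algebras}

We call $(H,\mf v)$ as above a \emph{pair}, and we also write $z$ for the projection $H\to\C^\times$. A group or a rational cocharacter in a superscript denotes fixed points. Symbols such as $E^{\xi>0}$ and $E^{\xi'>0>\xi}$ denote sums of weight spaces.

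For a nilpotent $G$-orbit $\mc O$, the variety $\mc O^C$ is smooth with tangent spaces $\mf h\cdot x$. Hence $H$ has finitely many orbits on $\mf v_N$. Let $x\in\mf v_N$. The Levi factors of its stabilizer in $G\times\C^\times$ are the groups $Z_G(\phi)\times h(\C^\times)$, where $\phi:SL_2\to G$ is a Jacobson--Morozov homomorphism for $x$ and $h(z)=(\phi(\mathrm{diag}(z,z^{-1})),z)$. Choose $\phi$ so that this Levi factor contains $C$. Then $h$ is a cocharacter of $H$, which we call associated to $x$. We have
\[
Z_H(x)=F\ltimes Z^+,\qquad F=Z_H(x)^h ,
\]
with $F$ reductive and $Z^+$ unipotent, and $Z^+$ acts simply transitively on the associated cocharacters. By $\mf{sl}_2$-theory,
\begin{equation}\label{eq:weights}
\text{$h$ has positive weights on $\mf z^+$ and negative weights on $\Sigma:=\mf v/\mf h\cdot x$.}
\end{equation}

Call a finite group \emph{admissible} if its order is a unit in $k$. Let $D'\subset H$ be diagonalizable with admissible $\pi_0(D')$. Then $(H^{D'},\mf v^{D'})$ is a pair whose stabilizers again have admissible component groups. Indeed, in a connected group the fixed points of a torus are connected, and those of an automorphism of prime order $p$ have a $p$-group of components \cite[\S8--9]{Ste}. So the same $k$ serves for all pairs below.

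\subsection{Cuspidal data}\

A \emph{Cartan coset} of $F$ is a set $S=sT$, where $s\in F$ is semisimple and $T$ is a maximal torus of $Z_F(s)$. It generates a diagonalizable group $D=\langle S\rangle$, a Cartan subgroup in the sense of \cite{Seg}. We need the following standard facts \cite{Seg,Ste}. There are finitely many Cartan cosets up to conjugacy, $D^\circ=T=Z_F(S)^\circ$, and $T_F=Z_{F^\circ}(T)$ is a maximal torus. The nonzero weights of $T$ on $\mf f$ form a root system $\Phi$, possibly non-reduced. Note that $h$ takes values in $T$. Put
\[
A=Z_F(S)/D,\qquad \hat W=N_F(S)/D .
\]
The order of $s$ in $\pi_0(F)$ annihilates $\pi_0(T_F^s)$, so $A$ and $\pi_0(D)$ are admissible. By \eqref{eq:weights}, the orbits $H^Tx\subset\mf v^T$ and $H^Dx\subset\mf v^D$ are open. Furthermore
\begin{equation}\label{eq:T}
\text{$T$ is the largest central torus of $H^T$ that acts trivially on $\mf v^T$,}
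\end{equation}
because such a torus lies in $Z_F(S)$.

The reductive group $M=Z_G(CD\cap G)^\circ$ contains the image of $\phi$. It satisfies $\mf m^h=\mf v^D$ and $(H^D)^\circ=M^h\times h(\C^\times)$. Since $Z_M(\phi)\subset Z_F(S)$, the element $x$ is distinguished in $\mf m$, and $Z(M)^\circ=T\cap G$. There is a homomorphism $\pi_0(Z_M(x))\to A$ with normal image.

\begin{defn}
A \emph{datum} is a tuple $\mf d=(x,h,S,\rho)$ with $\rho\in\mathrm{Irr}(A)$. It is \emph{cuspidal} if the local system on $Mx$ defined by $\rho$ is a sum of cuspidal local systems in the sense of \cite{Lus1}. It is \emph{discrete} if $(H^T,\mf v^T)=(H,\mf v)$.
\end{defn}

For $C=1$ and $S=T$, the cuspidal data are the cuspidal quasi-supports of \cite{AMS1,Sol}. In general $\rho$ is trivial on $S$. Representations of $\pi_0(Z_F(S))$ on which $S$ acts by another scalar appear as data for $G\times\mu_r$, with suitable $r$.

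\subsection{Nil-Hecke algebras and weighted Hecke algebras}\

Fix a datum. Representation rings have coefficients in $k$. Let $e_S\in R(D)$ be the characteristic function of $S$. Then $\Lambda=e_SR(D)$ is a Laurent polynomial ring, with fraction field $\K$. For a virtual representation $E=\sum m_\chi\chi$ of $D$ without trivial weight, put
\[
\eu(E)=\prod\nolimits_\chi(1-\chi)^{m_\chi}\in\K^\times .
\]
Weights that are trivial on $T$ contribute units of $\Lambda$, and $\eu(E)/\eu(E^\vee)$ is a unit.

As $k$ is a B\'ezout domain containing all roots of unity, $k[A]$ is a product of matrix algebras. Let $e_\rho$ be a primitive idempotent belonging to $\rho$, and let $W$ be the stabilizer of $\rho$ in $\hat W/A$. Then $e_\rho k[\hat W]e_\rho$ is a twisted group algebra of $W$, with a basis $\{N_w\}$. We work inside
\[
\mc R=e_\rho(\K\rtimes\hat W)e_\rho=\bigoplus\nolimits_{w\in W}\K N_w ,
\]
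and write $a=\sum a_wN_w$ for its elements.

A \emph{root} is a weight $\chi$ of $D$ on $\mf f$ with $\chi|_T\neq1$. The group $F_\chi=Z_F(\ker\chi)^\circ$ has maximal torus $T$ and semisimple rank one. So $\chi$ has multiplicity one and $\chi^2$ is not a root. The Weyl group of $F_\chi$ gives an involution $\sigma_\chi\in\hat W$, which commutes with $A$ and therefore fixes the datum. The \emph{nil-Hecke algebra} $\mc N\subset\mc R$ is generated by $\Lambda$, the $N_w$ and the elements
\[
\partial_\chi=(1-\chi)^{-1}(1-\sigma_\chi)e_\rho .
\]

Choose a positive system in $\Phi$, and put $d_w=\prod(1-\chi)$, the product over the roots with $\chi>0>w^{-1}\chi$. Write $w'<w$ if these elements act on $T$ as $u'\gamma$ and $u\gamma$, where $\gamma$ preserves the positive system and $u'<u$ in the Bruhat order on the Weyl group of $\Phi$. We say that $a$ has \emph{leading term} $a_wN_w$ if $a_{w'}=0$ unless $w'=w$ or $w'<w$.

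\begin{lem}\label{lem:bw}
For every $w\in W$ there is a $b_w\in\mc N$ with leading term $d_w^{-1}N_w$.
\end{lem}
\begin{proof}
If $w$ preserves the positive system, take $N_w$. Suppose that $w$ acts on $T$ as a simple reflection, so that $d_w$ involves the roots on one ray. Two distinct such roots satisfy, in some order, $\chi'=\zeta\chi^j$ on $S$, with $j\in\{1,2\}$ and $1-\zeta\in k^\times$. So the $1-\chi$ are pairwise comaximal, and $d_w^{-1}=\sum_\chi f_\chi/(1-\chi)$ with $f_\chi\in\Lambda$. Take $b_w=-\sum_\chi f_\chi\partial_\chi\sigma_\chi N_w$. In general, multiply such elements along a reduced expression.
\end{proof}

Call $\xi\in X_*(T)_\Q$ \emph{generic} if $\langle z,\xi\rangle>0$ and $(H^\xi,\mf v^\xi)=(H^T,\mf v^T)$. The $\sigma_\chi$ move every generic $\xi$ to a dominant one. Let $\Xi$ contain one dominant generic $\xi$ for each pattern of signs that such cocharacters have on the $T$-weights of $\mf h\oplus\mf v$. Put
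\[
\Theta=\Sigma-(\mf z^+)^\vee,\qquad n_\xi=\eu(\Theta^{\xi>0}),\qquad \mc B(\xi',\xi)=\mc N\cap n_{\xi'}\mc Nn_\xi^{-1}.
\]

\begin{defn}
The \emph{weighted Hecke algebra} of a cuspidal datum $\mf s$ is $\mc B_{\mf s}=\bigoplus_{\xi',\xi\in\Xi}\mc B(\xi',\xi)$, with matrix multiplication.
\end{defn}

All weights of $\Theta$ are negative on $h$. So two of them which are proportional on $T$ lie on the same ray, and
\begin{equation}\label{eq:coprime}
\text{the factors of $\eu(\Theta)$ from different rays in $X^*(T)_\Q$ are coprime.}
\end{equation}
By Gauss's lemma, divisibility by such factors can be tested over $\overline\Q$.

\section{Equivariant motives and equivariant $K$-theory}\label{sec:motives}

All varieties are equivariantly quasi-projective over $\C$. Let $\mc K_H(X)$ be the category of $\mathrm{KGL}$-modules in the motivic stable homotopy category of the stack $X/H$, with scalars extended along $K(\C)\to\Z\to k$. These are the reduced $K$-motives of \cite[\S2]{Ebe2}. We use the following properties \cite{Hoy1,Hoy2,Ebe2}.
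\begin{itemize}
\item There are six operations, with base change, localization, purity and Gysin maps. For smooth $f$ one has $f^!\cong f^*$, and the objects $f_!\one$ with $f$ smooth are compact generators. For a smooth $H$-variety $V$ we denote this object of $\mc K_H(\pt)$ by $[V]$.
\item If $f$ is an \emph{affine bundle}, meaning a composite of torsors under vector bundles, then $f^*$ is fully faithful and $f_!\one\cong\one\cong f_*\one$. In particular $\mc K_H(Hx)\simeq\mc K_F(\pt)$.
\item Let $\omega_Z$ be the $!$-pullback of $\one$ from the point. Then $\Hom(\one,\omega_Z)=G_0^H(Z)\otimes k$, compatibly with proper direct images and with restriction to open subsets.
\item Everything is linear over $\mc K(\pt)$, where $\End^*(\one)=k$. We write $\uHom(B,B')\in\mc K(\pt)$ for the enriched Hom. For diagonalizable $D$ and $Q\in\mc K(\pt)$ one has $\uHom_D(\one,Q)=R(D)\otimes Q$.
\end{itemize}
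By equivariant resolution of singularities, the compact objects are generated by the $f_*\one$ with $f$ projective and with smooth source. Hence Verdier duality is an anti-involution on them. It exchanges $f_!\one$ and $f_*\one$ for every $f$ with smooth source. A \emph{Chow motive} is a retract of $[V]\in\mc K(\pt)$ with $V$ smooth and projective.

Let $\mc K_H^c(\mf v_N)$ be the thick subcategory generated by the $f_!\one$ for equivariant maps $f:H/D\to\mf v_N$, where $D$ is diagonalizable and $\pi_0(D)$ is admissible. For a component $S$ which generates such a $D$, and a $D$-stable affine subspace $E\subset\mf v_N$, put
\[
I(E,S)=e_Sf_!\one,\qquad f:H\times^DE\to\mf v_N .
\]
The standard object of a datum $\mf d$ is $\Delta_{\mf d}=e_\rho I(\{x\},S)$. Here $A$ acts by right translations. We abbreviate $\epsilon=e_Se_\rho$.

The $\Delta_{\mf d}$ generate $\mc K_H^c(\mf v_N)$. Indeed, transfer reduces this to the objects $I(\{y\},S)$. Such an $S$ lies in a Cartan coset $S_1$ of a Levi factor of $Z_H(y)$, and $\langle S_1\rangle/\langle S\rangle$ is a torus. So $I(\{y\},S)$ is a retract of a Koszul complex on $I(\{y\},S_1)$.

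\subsection{Reduction to Cartan subgroups}\

\begin{lem}\label{lem:nilp}
Let a diagonalizable group $D$ act on $V$. Let $f$ be a $k$-linear combination of classes of equivariant vector bundles, whose restriction to $R(D_v)$ is zero for all $v\in V$. Then $f$ acts nilpotently on $\one\in\mc K_D(V)$.
\end{lem}
\begin{proof}
Embed $D$ in a torus. By the generic slice theorem \cite[Proposition 4.10]{Tho}, $V/D$ has a finite stratification by stacks $V_i\times BD_i$ with $V_i$ smooth and connected. In $K_0(V_i)\otimes R(D_i)$ all coefficients of $f$ have rank zero, so $f$ is nilpotent there. Now use the localization triangles.
\end{proof}

Suppose that the component $S$ generates $D$. By the lemma, a nonzero element of $e_SR(D)$ kills $V\setminus V^D$. If $D^\circ$ acts trivially, then $e_S$ itself does. After the corresponding localization, restriction to fixed points is therefore an equivalence, and it commutes with $f^*$, $f_*$ and $f_!$. We refer to this as \emph{concentration}.

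\begin{lem}\label{lem:cartan}
Let $F$ be reductive with admissible $\pi_0(F)$, and let $B\in\mc K_F(\pt)$. If $\uHom_{\langle S\rangle}(e_S\one,B)=0$ for all Cartan cosets $S$, then $B=0$. Consequently the functors $\uHom(\Delta_{\mf d},-)$ are jointly conservative on $\mc K_H(\mf v_N)$.
\end{lem}
\begin{proof}
Let $D=\langle S\rangle$ and let $V$ be a smooth projective $D$-variety. By the Bia{\l}ynicki-Birula decomposition for $T$ and concentration, $e_S[V]$ is an extension of objects $e_S\one\otimes Q$ with $Q\in\mc K(\pt)$. So the hypothesis says that $e_SB|_D=0$ for all $S$.

If $V$ is a smooth projective $F$-variety with $R\Gamma(V,\mc O)=\C$, then $\one$ is a retract of $[V]$. Applying this to the flag variety, we may replace $F$ by the normalizer of a Borel subgroup and a maximal torus in it. The Cartan cosets of that group are Cartan cosets of $F$. So let $F^\circ$ be a torus.

The unit of $R(\pi_0(F))$ is a $k$-linear combination of functions induced from characteristic functions of generators of cyclic subgroups. By transfer we may assume that $F=\langle F^\circ,s\rangle$ and $B=eB$, where $e$ is the characteristic function of $sF^\circ$. Let $D$ be generated by the Cartan coset through $s$. The components of $D$ inside $sF^\circ$ are Cartan cosets, so transfer gives $B|_D=0$.

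Now $F/D$ is a torus, on which $s$ fixes no nonzero cocharacter. Let $V$ be a smooth projective $F$-equivariant compactification of it. This is a toric variety. No nonzero cone of its fan is $s$-stable, so the stabilizers of boundary points do not meet $sF^\circ$. Thus $e[V]\cong e[F/D]$, and $B$ is a retract of $B\otimes[F/D]=0$.
\end{proof}

\subsection{Cleanness}\

Fix $(x,h,S)$. Let $\nu$ be a rational cocharacter of $H^D$ which does not lie in $T$, and let $y\in(\mf v^D)^\nu$. Consider the smooth $A$-variety
\[
X_{\nu,y}=\{gD\in H^D/D:\ gx\in y+(\mf v^D)^{\nu>0}\}.
\]
We call a cuspidal datum \emph{good} if $e_{\rho'}[X_{\nu,y}]=0$ in $\mc K(\pt)$ for all such $\nu,y$ and all cuspidal $\rho'\in\mathrm{Irr}(A)$. Theorem \ref{thm:gen} will show that this always holds. Write $L=H^T$ and $\mf w=\mf v^T$, and let $\iota:L/D\to\mf w$ be the orbit map of $x$.

\begin{lem}\label{lem:clean}
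\begin{enumerate}[\textup{(}a\textup{)}]
\item For every datum, $\epsilon\iota_!\one\to\epsilon\iota_*\one$ is an isomorphism over the open orbit. For a good datum it is an isomorphism on $\mf w$.
\item Let the datum be good, and let $\nu$ be a rational cocharacter of $L$ not in $T$. Let $r:\iota^{-1}(\mf w^{\nu\geq0})\to\mf w^\nu$ be the projection. Then $\epsilon r_!\one=0$ in $\mc K_{L^\nu}(\mf w^\nu)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $B$ be the stalk at a point $y$ of the cone in (a), or of the object in (b). By Lemma \ref{lem:cartan} it suffices to show $B|_{D_1}=0$ for each Cartan subgroup $D_1$ of a Levi factor of the stabilizer of $y$. Note that $T\subset D_1$, and that $T$ acts trivially on all varieties involved.

Put $n=|\pi_0(D)|\,|\pi_0(D_1)|$ and $D_2=\{d\in D_1:d^n\in T\}$. Then $D_1/D_2$ is a torus, and $D_2$ contains all stabilizers of $D_1$ on $L/D$. Let $\chi_i$ be a basis of $X^*(D_1/D_2)$. By Lemma \ref{lem:nilp}, the $1-\chi_i$ act nilpotently on $B|_{D_1}$. Their Koszul complex is $B\otimes[D_1/D_2]$, so it suffices to show $B|_{D_2}=0$. By Lemma \ref{lem:cartan} again, we need $e_{S'}B|_{\langle S'\rangle}=0$ for each component $S'$ of $D_2$.

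By concentration we may pass to the fixed points of $S'$. The product $e_{S'}e_S$ vanishes at a fixed point $gD\in L/D$ unless $g^{-1}S'g=S$. The remaining points form finitely many translates of $H^D/D$. So we may replace $\iota$ by $\iota^D:H^D/D\to\mf v^D$, with $D$ acting trivially.

The stalks in (b) are now given by the $e_\rho[X_{\nu,y}]$, which proves (b). Over the open orbit $\iota^D$ is finite, which proves the first part of (a).

Let $y\in\mf v^D$ lie outside the open orbit. Let $\nu$ be the inverse of a cocharacter of $H^D$ associated to $y$. It has positive weights on the nonzero normal space to $H^Dy$. So $\nu$ is not in $T$, and with $E=y+(\mf v^D)^{\nu>0}$ the map $H^D\times E\to\mf v^D$ is smooth. Hence $\iota^D_*$ commutes with restriction to $E$. We use Springer's contraction lemma: for a $\C^\times$-equivariant object on a vector space with positive weights, the direct image to the point equals the stalk at the origin. Its proof needs only homotopy invariance and smooth base change, see \cite{SoWe}. It shows that the stalk of $\iota^D_*\one$ at $y$ is the dual of $[X_{\nu,y}]$. For a good datum $e_\rho$ kills this.
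\end{proof}

Let $\xi$ be generic, and let $P=LU\subset H$ be the parabolic subgroup it defines. Put
\[
\mu:Y=H\times^{DU}(x+\mf v^{\xi>0})\to\mf v_N,\qquad K_\xi=K_{\mf s,\xi}=\epsilon\mu_!\one\cong e_\rho I(x+\mf v^{\xi>0},S).
\]
The map $\mu$ factors through $H\times^P\mf v^{\xi\geq0}$, which is projective over $\mf v_N$. After restricting the equivariance from $P$ to $L$, the first factor is a smooth base change of $\iota$. So for good data, Lemma \ref{lem:clean} gives
\begin{equation}\label{eq:clean}
K_\xi=\epsilon\mu_!\one\xrightarrow{\ \sim\ }\epsilon\mu_*\one .
\end{equation}
In particular the Verdier dual of $K_\xi$ is the corresponding object for $\rho^\vee$.

Let $\mc O=Hx$. The attracting set of $x$ in $\mc O$ is an affine space with tangent space $\mf u\cdot x$, and it contains the closed orbit $Ux$. Hence
\begin{equation}\label{eq:Ux}
\mc O\cap(x+\mf v^{\xi>0})=Ux,\quad\text{with normal space $\Sigma^{\xi>0}$ in $x+\mf v^{\xi>0}$.}
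\end{equation}
Let $\xi_0$ be dominant, generic and close to $h$. Then $\Sigma^{\xi_0>0}=0$ and $n_{\xi_0}=1$, and for every datum
\begin{equation}\label{eq:small}
e_\rho I(x+\mf v^{\xi_0>0},S)\cong\Delta_{\mf d}.
\end{equation}

\subsection{Geometric construction of weighted Hecke algebras}\

\begin{thm}\label{thm:hom}
Let $\mf s,\mf s'$ be good data, with dominant generic cocharacters $\xi,\xi'$. Write $K=K_{\mf s,\xi}$ and $K'=K_{\mf s',\xi'}$.
\begin{enumerate}[\textup{(}a\textup{)}]
\item $\uHom(K,K')$ is a direct sum of copies of $\one$. It is zero unless $\mf s$ and $\mf s'$ are conjugate.
\item For $\mf s=\mf s'$ there are isomorphisms, compatible with composition,
\[
\Hom(K,K')\cong\epsilon\big(G_0^H(Y\times_{\mf v}Y')\otimes k\big)\epsilon\cong\mc B(\xi',\xi).
\]
\item The elements $n_\xi$ and $p_w=\eu(\Theta^{\xi'>0>w\xi})$ lie in $\Lambda$. The left $\Lambda$-module $\mc B(\xi',\xi)$ is free. Any family in it with leading terms $p_wd_w^{-1}N_w$, $w\in W$, is a basis.
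\end{enumerate}
\end{thm}
\begin{proof}
(a) Put $Z=Y\times_{\mf v}Y'$. By \eqref{eq:clean} and base change, $\uHom(K,K')=\epsilon'\,\uHom(\one,\omega_Z)\,\epsilon$. Stratify $Z$ by the $H$-orbits on $H/P\times H/P'$. To study one stratum, conjugate the first datum so that the orbit contains the base point and $\xi$ commutes with $\xi'$. Up to affine bundles, the stratum modulo $H$ is
\[
\big(\iota^{-1}(\mf w^{\xi'\geq0})\times_{\mf w\cap\mf w'}\iota'^{-1}(\mf w'^{\,\xi\geq0})\big)\big/(L\cap L').
\]
It contributes $\uHom(r_!\one\otimes r'_!\one,\omega)$. By Lemma \ref{lem:clean}.b, the idempotents kill this unless $\xi'$ lies in $T$ and $\xi$ lies in $T'$.

In the remaining case $(L,\mf w)=(L',\mf w')$, and $T=T'$ by \eqref{eq:T}. Both $x$ and $x'$ lie in the open orbit, so we may assume $x=x'$. Then $h=h'$, as these associated cocharacters commute. The above stack becomes $D'\backslash F^T/D$. By Lemma \ref{lem:nilp}, $e_Se_{S'}$ kills the complement of the finite set $\{fD:fSf^{-1}=S'\}$. Each point of that set contributes $\Lambda\otimes\one$.

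The filtration by strata splits, since $\Hom(\one,\one[1])=0$. The total is zero unless $(x,h,S)$ and $(x',h',S')$ are conjugate. If they are equal, it is $\Lambda\otimes e_{\rho'}k[\hat W]e_\rho\otimes\one$. This proves (a), and the first isomorphism in (b).

For $\mf s=\mf s'$ we also obtain a $\Lambda$-basis $\{t_w\}_{w\in W}$ of $\Hom(K,K')$. The class $t_w$ is supported on the closure of the smooth stratum $Z_w$ belonging to $P'wP$, and it restricts to $N_w$ on the above finite subset of that stratum.

We prove the rest of (b) and (c) in four steps.

\emph{Step 1: matrices.} By \eqref{eq:Ux}, the fibre $Y_x$ is $Z_H(x)/D(U\cap Z_H(x))$. It is an affine bundle over $F/DU_F$, where $U_F=U\cap F$. This bundle has an $F$-equivariant section, with normal space $(\mf z^+)^{\xi<0}$.

Take the stalk of $e_S\mu_!\one$ at $x$, restrict it to $D$ and tensor with $\K$. By concentration we get the $\K$-valued functions on $\hat W\subset Y_x$. Morphisms commute with the semilinear action of $\hat W$ by left translations. So they act by
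\[
(a\varphi)(u)=\sum\nolimits_w{}^ua_w\,\varphi(uw)
\]
for unique $a_w\in\K$. After applying $e_\rho$ this gives maps $\Psi:\Hom(K,K')\to\mc R$, compatible with composition.

\emph{Step 2: leading coefficients.} Let $\ell(w)=\dim P'wP$. The coefficient of $\Psi(t_w)$ at $w'$ depends only on the class of $t_w$ near $(w',1)\in Z$. So it is zero unless $w'=w$ or $\ell(w')<\ell(w)$.

Near $(w,1)$, the morphism $t_w$ consists of pullback to $Z_w$, multiplication by a $K$-class, and the Gysin map to $Y'$. At these points the $D$-fixed loci of $Y$, $Y'$ and $Z_w$ are \'etale over $\mf v^D$. By the self-intersection formula, the Gysin map becomes multiplication by the Euler class of the difference of the tangent spaces of $Y'$ and $Z_w$ (compare \cite[\S5.11]{ChGi}). Modulo weights trivial on $T$, these tangent spaces are
\[
\mf v^{\xi'>0}+\mf h-\mf h^{\xi'>0}\qquad\text{and}\qquad \mf v^{\xi'>0,\,w\xi>0}+\mf h-\mf h^{\xi'>0,\,w\xi>0}.
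\]
So up to a unit, $\Psi(t_w)_w=\eu\big((\mf v-\mf h)^{\xi'>0>w\xi}\big)$. In particular $\Psi$ is injective.

Put $u_\xi=\eu((\mf z^+)^{\xi<0})$, and from now on identify a morphism $t$ with $u_{\xi'}^{-1}\Psi(t)u_\xi$. We have $\mf v-\mf h=\Sigma-\mf z^+-\mf f$. Hence, after rescaling $t_w$ by a unit,
\begin{equation}\label{eq:tw}
t_w\in p_wd_w^{-1}N_w+\sum\nolimits_{\ell(w')<\ell(w)}\K N_{w'} .
\end{equation}

We claim that $w'<w$ implies $\ell(w')<\ell(w)$. As $\ell(w)$ depends only on the action of $w$ on $T$, it is enough to take $w'=\sigma_\chi w$ with $\chi>0>w^{-1}\chi$. Then $P'wP$ contains a dense subset of $F_\chi w$, so $w'$ lies in its closure. On the other hand $wP$ is the only $T$-fixed point of $P'wP/P$, so $w'\notin P'wP$. This proves the claim.

\emph{Step 3: the nil-Hecke algebra.} Let $i:\mc O\to\mf v_N$ be the inclusion, and let $\pi:F/DU_F\to\pt$. By \eqref{eq:clean} and \eqref{eq:small}, $K_{\xi_0}=i_!J$ with $J=\epsilon\pi_!\one\cong\epsilon\pi_*\one$.

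The algebra $\End(J)=\End(K_{\xi_0})$ contains $\Lambda$. It contains the $N_w$, since $\hat W$ acts on the affine bundle $F/D$ over $F/DU_F$. It also contains $\partial_\chi$. Indeed, $F/D\to F/DF_\chi$ is an affine bundle followed by a $\mathbb P^1$-bundle, and pushing and pulling along the latter gives the Demazure operator $1-\partial_\chi$. So $\mc N\subset\End(J)$.

For $\xi=\xi'=\xi_0$ we have $p_w=1$. By \eqref{eq:tw} and the claim, the $b_w$ of Lemma \ref{lem:bw} are then related to the $t_w$ by a unitriangular matrix. Therefore $\End(J)=\mc N$, with $\Lambda$-basis $\{b_w\}$. It follows that
\begin{equation}\label{eq:top}
a_w\in d_w^{-1}\Lambda\quad\text{if $a\in\mc N$ and $w$ is maximal in the support of $a$.}
\end{equation}

\emph{Step 4: stalks and costalks.} The Gysin map of the section in Step 1 is an isomorphism $J\to i^*K_\xi$. On fixed points it is multiplication by $u_\xi$. So our embedding in $\mc R$ is just $t\mapsto i^*t\in\End(J)$, and it takes values in $\mc N$. By \eqref{eq:tw} and \eqref{eq:top}, $p_w\in\Lambda$. Taking $w=1$ and $\xi=\xi_0$ gives $n_{\xi'}\in\Lambda$.

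By \eqref{eq:clean}, base change and purity, $i^!K_\xi$ is the $\epsilon$-part of the $*$-direct image of $\one$ from $Y_x$. So $i^!K_\xi\cong J$ as well. By \eqref{eq:Ux}, the natural map $i^!K_\xi\to i^*K_\xi$ is multiplication by $\eu(\Sigma^{\xi>0})$ on fixed points. As an endomorphism of $J$ it is therefore $n_\xi$, up to a unit. Naturality gives $t\,n_\xi\in n_{\xi'}\mc N$. Thus $\Hom(K,K')\subset\mc B(\xi',\xi)$.

Conversely, let $a\in\mc B(\xi',\xi)$, and let $w$ be maximal in its support. Apply \eqref{eq:top} to $a$ and to $n_{\xi'}^{-1}an_\xi$. This gives
\[
d_wa_w\in\Lambda\cap\frac{n_{\xi'}}{{}^wn_\xi}\Lambda=\Lambda\cap\frac{p_w}{\eu(\Theta^{w\xi>0>\xi'})}\Lambda\subset p_w\Lambda,
\]
where the inclusion follows from \eqref{eq:coprime}. So we can reduce $a$ to zero by subtracting $\Lambda$-multiples of the $t_w$, in order of decreasing $\ell(w)$. The same works with any family as in (c).
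\end{proof}

\section{Description of $\mc K^c_H(\mf v_N)$ with Hecke algebras}\label{sec:description}

\subsection{A criterion for cuspidality}\

We need two results of Lusztig. Let $\mc E$ be an irreducible equivariant local system on a nilpotent orbit $\mc C$ of a connected reductive group. Consider proper parabolic subalgebras $\mf l'+\mf u'$ and nilpotent elements $y\in\mf l'$.
\begin{itemize}
\item If $\mc E$ is cuspidal, then $H_c^*(\mc C\cap(y+\mf u'),\mc E)=0$ for all such choices \cite[\S2]{Lus2}.
\item If $\mc E$ is not cuspidal, then for some choice this cohomology is nonzero in degree $2\dim(\mc C\cap(y+\mf u'))$ \cite[1.2 and 2.4]{Lus1}.
\end{itemize}

\begin{lem}\label{lem:criterion}
Let $(x,h,S,\rho)$ be a datum.
\begin{enumerate}[\textup{(}a\textup{)}]
\item If it is cuspidal, then $\rho$ does not occur in any $H_c^*(X_{\nu,y},\C)$.
\item If it is not cuspidal, then $\rho$ occurs in some $H^0(X_{\nu,y},\C)$.
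\end{enumerate}
\end{lem}
\begin{proof}
Let $\mc E$ be the local system on $\mc C=Mx$ defined by $\rho$. The variety $\mc C^h$ is the open orbit in $\mf v^D$. Changing $\nu$ by a multiple of $h$, we may regard it as a noncentral cocharacter of $M$ that commutes with $h$. It defines a proper parabolic subalgebra $\mf l'+\mf u'$. Then $X_{\nu,y}$ is an $A$-torsor over $(\mc C\cap(y+\mf u'))^h$, and $\rho$ corresponds to the restriction of $\mc E$. So (a) follows from the first result above and the localization theorem for the torus $h(\C^\times)$.

For (b) we use an argument from \cite{DLP}. Take a parabolic subgroup $P'=L'U'$ of $M$ and an element $y$ as in the second result. Embed $L'/Z_{L'}(y)^\circ$ as an open subset in a smooth $L'\times\C^\times$-variety $V'$ that is projective over $\mf l'_N$. Put $V=M\times^{P'}(V'\times\mf u')\to\mf m_N$. The fibre $V_x$ has the open subset
\[
\{g\in M:g^{-1}x\in y+\mf u'\}/Z_{L'}(y)^\circ U' .
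\]
So a constituent of $\rho|_{Z_M(\phi)}$ occurs in the permutation representation on the irreducible components of $V_x$.

The preimage in $V$ of the Slodowy slice at $x$ is smooth. By \eqref{eq:weights}, its points that have a limit under $h(z)$ as $z\to0$ are exactly those of $V_x$. So $V_x$ is partitioned into affine bundles over the components of $V_x^h$. Each irreducible component of $V_x$ is the closure of one piece. Hence our constituent occurs in $H^0(V_x^h)$.

Consider a point of $V_x^h$. After conjugating $P'$, it has the form $[1,v',u]$, where $P'$ is defined by a cocharacter $\nu$ of $M^h$ and $v'$ is fixed by $h$. Let $y'\in\mf l'$ be the image of $v'$. The $Z_M(\phi)$-equivariant map
\[
\{g\in M^h:gx\in y'+\mf u'\}\to V_x^h,\qquad g\mapsto[g^{-1},v',gx-y'],
\]
hits the given point. So our constituent occurs in $H^0$ of the source of one of these maps. This means that $\mc E$ has a nonzero section over $(\mc C\cap(y'+\mf u'))^h$.
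\end{proof}

\subsection{Vanishing and generation}\

\begin{lem}\label{lem:cell}
Let $\mc I$ be the thick subcategory generated by some objects $K_{\mf s,\xi}$ with good $\mf s$. Let $i:X\to\mf v_N$ be a closed union of orbits, such that $\mc I$ contains all $\Delta_{\mf d}$ supported on $X$. For $B\in\mc I$, the object $i_*i^!B$ lies in the localizing subcategory generated by these $\Delta_{\mf d}$.
\end{lem}
\begin{proof}
The inclusion of that subcategory has a right adjoint. So there is a triangle $B'\to i_*i^!B\to B''$, with $B'$ in the subcategory and $\Hom^*(\Delta_{\mf d},B'')=0$ for all these $\mf d$. By Theorem \ref{thm:hom}.a, $\uHom(\Delta_{\mf d},B'')$ lies in the localizing subcategory of $\mc K(\pt)$ generated by $\one$. It receives no nonzero maps from shifts of $\one$, so it is zero. As $B''$ is supported on $X$, Lemma \ref{lem:cartan} gives $B''=0$.
\end{proof}

\begin{thm}\label{thm:gen}
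Every cuspidal datum is good. The objects $K_{\mf s,\xi}$ lie in $\mc K_H^c(\mf v_N)$ and generate it as a thick subcategory.
\end{thm}
\begin{proof}
We use induction on $(\dim H+\dim\mf v,|\pi_0(H)|)$, ordered lexicographically. Goodness depends only on the pair $(H^D,\mf v^D)$. So all non-discrete cuspidal data are good. Let $\mc I$ be the thick subcategory generated by their objects $K_{\mf s,\xi}$. It is stable under Verdier duality.

Let $\eta$ be a rational cocharacter of $H$ with $\langle z,\eta\rangle>0$. Pullback and $!$-direct image along
\[
\mf v^\eta/H^\eta\leftarrow\mf v^{\eta\geq0}/H^\eta\to\mf v_N/H
\]
define a functor $\Ind_\eta$. By base change it sends $I(E,S)$ to $I(E+\mf v^{\eta>0},S)$. A cuspidal datum for $(H^\eta,\mf v^\eta)$ has $\eta$ in its torus, so it is also a cuspidal datum for $(H,\mf v)$. For $\xi$ in general position and small $\delta>0$, we have $\Ind_\eta K_{\mf s,\xi}\cong K_{\mf s,\eta+\delta\xi}$. By the induction hypothesis,
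\begin{equation}\label{eq:ind}
\Ind_\eta\,\mc K^c_{H^\eta}(\mf v^\eta)\subset\mc I\qquad\text{whenever }(H^\eta,\mf v^\eta)\neq(H,\mf v).
\end{equation}

\emph{Step 1: induced objects.} If $\mf d$ is not discrete, then $\Delta_{\mf d}\in\mc I$ by \eqref{eq:small} and \eqref{eq:ind}.

From now on let $(x,h,S)$ be discrete. Then $\mf v_N=\mf v$, and the orbit $j:\mc O\to\mf v$ of $x$ is open. By \eqref{eq:weights}, the data on the other orbits are not discrete. For $\nu,y$ as in the definition of $X_{\nu,y}$, \eqref{eq:T} and \eqref{eq:ind} give
\begin{equation}\label{eq:B}
B_{\nu,y}:=I(y+\mf v^{\nu>0},S)=\Ind_{h+\delta\nu}\,I(\{y\},S)\in\mc I .
\end{equation}

\emph{Step 2: goodness.} Let $\mf s=(x,h,S,\rho)$ be cuspidal. We may assume that $D$ is central in $H$ and acts trivially on $\mf v$, so that $F/D=A$. Then $\uHom(I(\{x\},S),B_{\nu,y})=\Lambda\otimes[X_{\nu,y}]$. By \eqref{eq:B} it suffices to show $\uHom(\Delta_{\mf s},K')=0$ for every generator $K'=K_{\mf s',\xi}$ of $\mc I$.

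We have $T\subset T'$. If $S\not\subset S'$, then $S\cap S'$ is empty and the vanishing follows from Lemma \ref{lem:nilp}. Otherwise $D$ acts trivially on $Y'$, and
\[
\uHom(\Delta_{\mf s},K')=\Lambda\otimes Q,\qquad Q=e_\rho e_{\rho'}[Y'_x]\in\mc K(\pt).
\]
The composite of restriction to $D$ and transfer to $F$ is multiplication by the regular representation of $A$, which equals $|A|$ on $S$. Hence $e_Sj^*K'$ is the object of $A$-invariants in $e_S[F/D]\otimes e_{\rho'}[Y'_x]$. So $j^*\Delta_{\mf s}\otimes Q$ is a retract of $j^*K'$. As $\uEnd(j^*\Delta_{\mf s})=\Lambda\otimes\one$, we find that
\begin{equation}\label{eq:retract}
Q^\vee\otimes Q\ \text{ is a retract of }\ \uEnd(j^*K').
\end{equation}

Embed $Y'$ as a dense open subset of a smooth $H$-variety $\overline Y$ with a projective map $f$ to $\mf v$. The isomorphism \eqref{eq:clean} factors through $f_*\one$, so $K'$ is a retract of $f_*\one$. Since $\mc O$ is open, $\overline Y_x$ is smooth and projective. Therefore $Q$ is a Chow motive.

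Let $Z=Y'\times_{\mf v}Y'$, with open subset $Z_{\mc O}$ over $\mc O$. For every smooth projective $V$, the restriction $G_0^H(Z\times V)\to G_0^H(Z_{\mc O}\times V)$ is surjective. So every map from a Chow motive to $\uEnd(j^*K')$ lifts to $\uEnd(K')$. By \eqref{eq:retract}, $Q^\vee\otimes Q$ is then a retract of $\uEnd(K')$, which is a sum of copies of $\one$ by Theorem \ref{thm:hom}.a. Thus
\[
Q^\vee\otimes Q\cong\one^{\oplus r},\qquad r=(\dim Q)^2 ,
\]
where $\dim Q$ is the categorical dimension.

The categorical trace of an automorphism of a smooth variety is its Lefschetz number, as one sees from the Betti realization of the motivic stable homotopy category. So $\dim Q$ is the Euler characteristic of $e_\rho e_{\rho'}H_c^*(Y'_x,\C)$. Since $\mf s'$ is not discrete, $\xi$ does not lie in $T$. Inversion defines an $A$-equivariant torsor $X_{\xi,x'}\to Y'_x$ under the group $D'U'/D$. If $\rho$ occurred in $H_c^*(Y'_x)$, it would occur in $H_c^*(X_{\xi,x'})$: pass to the intermediate finite cover, and look at the highest degree in the Leray spectral sequence. That contradicts Lemma \ref{lem:criterion}.a. So $r=0$. Finally $Q$ is a retract of $Q\otimes Q^\vee\otimes Q=0$.

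\emph{Step 3: generation.} Let $\mf d=(x,h,S,\rho)$ be any discrete datum. If it is cuspidal, then $\Delta_{\mf d}=K_{\mf d,h}$. Suppose that it is not. By Lemma \ref{lem:criterion}.b, some $X_{\nu,y}$ has a connected component $X^\circ$ whose stabilizer $A'\subset A$ fixes a nonzero vector of $\rho$.

By concentration, $j^*B_{\nu,y}$ is the $e_S$-part of the motive of $(X^\circ/A')\times BD$ over $\mc O/H=BF$. The finite \'etale cover $X^\circ\times BD$ maps to $BF$ through $BD$. So a point of $X^\circ$ gives a map $j^*I(\{x\},S)\to j^*B_{\nu,y}$. Transfer to the cover, followed by projection to $BD$, gives a map back. The composite is $\sum_{a\in A'}a$. Hence $j^*\Delta_{\mf d}$ is a retract of $j^*B_{\nu,y}$.

Apply Lemma \ref{lem:cell} to the complement of $\mc O$, which Step 1 allows. It shows that $j_*j^*B_{\nu,y}$ lies in the localizing subcategory generated by $\mc I$. So does its retract $j_*j^*\Delta_{\mf d}$, which equals $\epsilon\iota_*\one$ by Lemma \ref{lem:clean}.a. This object is compact, so it lies in $\mc I$. Its Verdier dual is the standard object for $\rho^\vee$. Starting from $\rho^\vee$ instead, we get $\Delta_{\mf d}\in\mc I$.

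So all $\Delta_{\mf d}$ lie in the thick subcategory generated by all $K_{\mf s,\xi}$. The converse follows from Lemma \ref{lem:cell} with $X=\mf v_N$, and compactness.
\end{proof}

\subsection{An equivalence of categories}\

\begin{thm}\label{thm:main}
Let $\mf s$ run through the $H$-conjugacy classes of cuspidal data. There is an equivalence of stable $\infty$-categories
\[
\mc K_H^c(\mf v_N)\longrightarrow\bigoplus\nolimits_{\mf s}\Perf(\mc B_{\mf s}),
\]
which sends $\bigoplus_{\xi\in\Xi}K_{\mf s,\xi}$ to the right module $\mc B_{\mf s}$. The objects $K_{\mf s,\xi}\otimes Q$ with $Q\in\mc K(\pt)$ generate all of $\mc K_H(\mf v_N)$.
\end{thm}
\begin{proof}
By Theorem \ref{thm:gen}, the finite sum $\bigoplus_{\mf s,\xi}K_{\mf s,\xi}$ generates $\mc K^c_H(\mf v_N)$, and Theorem \ref{thm:hom} applies to it. So its derived endomorphism algebra is $\prod_{\mf s}\mc B_{\mf s}$, in degree zero. Morita theory gives the equivalence. The last assertion follows from Lemma \ref{lem:cartan}.
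\end{proof}

Now let $C=1$. Then $T=T_G\times h(\C^\times)$ with $T_G=T\cap G$. As a representation of $(D\cap G)\times SL_2$, the Lie algebra $\mf g$ is a sum of terms $\chi\boxtimes V_j$, where $V_j$ has highest weight $j$. For a ray $\alpha$ in $X^*(T_G)_\Q$ put
\begin{equation}\label{eq:c}
c_\alpha=\prod_{(\chi,j):\ \chi|_{T_G}\in\alpha}\frac{1-\chi z^{-j-2}}{1-\chi z^{-j}}=\frac{n_\alpha}{d_\alpha},\qquad d_\alpha=\prod_{\text{roots $\chi$ on }\alpha}(1-\chi).
\end{equation}
Let $\xi_\infty=\lambda+\delta h$, with $\lambda\in X_*(T_G)$ dominant and in general position, and $\delta>0$ small. Let $\mf u_\lambda=\mf g^{\lambda>0}$, and let $P_\lambda\subset G$ be the corresponding parabolic subgroup. For $\xi_\infty$ we have $Y=G\times^{P_\lambda}(\tilde{\mc C}\times\mf u_\lambda)$, where $\tilde{\mc C}$ is a homogeneous space over the $Z_G(T_G)$-orbit of $x$. So $K_{\xi_\infty}$ is parabolically induced, and for $S=T$ it is the counterpart of the object $K_N$ of \cite{Sol}. Put $\mc H_{\mf s}=\End(K_{\xi_\infty})$, and let $\Gamma\subset W$ be the stabilizer of the positive system.

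\begin{thm}\label{thm:hecke}
\begin{enumerate}[\textup{(}a\textup{)}]
\item The subalgebra $\mc H_{\mf s}\subset\mc R$ is generated by $\Lambda$, the $N_\gamma$ with $\gamma\in\Gamma$, and the elements $n_\alpha\partial_\chi=c_\alpha(1-\sigma_\chi)e_\rho$, where $\alpha$ is a simple ray of $\Phi$ and $\chi$ is a root on it.
\item There is an $m\geq1$ such that $K_{\xi_\infty}$ generates its block after inverting $1-z^m$. Over that localization, $\mc H_{\mf s}$ and $\mc B_{\mf s}$ are Morita equivalent.
\end{enumerate}
\end{thm}
\begin{proof}
(a) The element $n=n_{\xi_\infty}\in\Lambda$ is the product of the $n_\alpha$ over the rays that are positive on $\lambda$. By \eqref{eq:coprime} each of these $n_\alpha$ lies in $\Lambda$. As a polynomial in a primitive character on $\alpha$, it has constant term $1$ and the same degree as $d_\alpha$. So $n_{\pm\alpha}=1$ if $\alpha$ carries no root.

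It follows that $\Gamma$ fixes $n$, and that $\sigma_\chi$ fixes $n/n_\alpha$ for simple $\alpha$. Thus $n^{-1}(n_\alpha\partial_\chi)n=\partial_\chi n_\alpha\in\mc N$, and the listed elements lie in $\mc N\cap n\mc Nn^{-1}=\mc H_{\mf s}$. They generate $n_\alpha b_w$ whenever $w$ acts on $T$ as the simple reflection of $\alpha$. Products along reduced expressions have leading terms $p_wd_w^{-1}N_w$. By Theorem \ref{thm:hom}.c they form a basis.

(b) Fix $\xi\in\Xi$ and a maximal ideal $\mf p\subset\Lambda$. Let $E$ be the set of weights $\chi$ of $\Theta$ with $1-\chi\in\mf p$. If $z|_T$ lies in the $\Q$-span of $E|_T$, then $1-z^m\in\mf p$ for an $m$ that depends only on $E$. Choose one $m$ for all the finitely many possible $E$, and suppose $1-z^m\notin\mf p$.

Then some $\eta\in X_*(T)_\Q$ is orthogonal to $E$ and satisfies $\langle z,\eta\rangle=\langle z,\xi\rangle$. Now $\xi-\eta$ lies in $X_*(T_G)_\Q$. Perturb it to a generic $\xi'=\lambda'+\delta h$ as above, which has the same signs on $E$ as $\xi$. By the proof of (a), $n_{\xi'}={}^wn$ for a $w\in W$ that moves the dominant chamber to that of $\lambda'$.

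The elements $p=\eu(\Theta^{\xi>0>\xi'})$ and $p'=\eu(\Theta^{\xi'>0>\xi})$ lie in $\Lambda\setminus\mf p$, and $p\cdot{}^wn=p'n_\xi$. Therefore $pN_w\in\mc B(\xi,\xi_\infty)$ and $N_w^{-1}p'\in\mc B(\xi_\infty,\xi)$. So the endomorphism $pp'$ of $K_\xi$ factors through $K_{\xi_\infty}$. As $\mf p$ varies, these elements generate the unit ideal of $\Lambda[(1-z^m)^{-1}]$. Hence $K_\xi$ becomes a retract of a finite sum of copies of $K_{\xi_\infty}$.
\end{proof}

We make part (a) explicit for $S=T$. Then each ray of $\Phi$ carries one root $\chi$, and $W=W(F^\circ,T)\rtimes\Gamma$. Let $\theta$ be the shortest weight of $\mf g$ on a simple ray $\alpha$. By Lusztig's list in \cite[\S2]{Lus2}, the only other possible weight on $\alpha$ is $\theta^2$, and its weight space is a line. Let $\kappa-2$ be the largest $j$ in \eqref{eq:c}, so that $\kappa$ is the parameter called $k(\alpha)$ in \cite{Sol}. Since $n_\alpha\in\Lambda$, the product \eqref{eq:c} telescopes to
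\[
c_\alpha=\frac{1-\theta z^{-\kappa}}{1-\theta}\qquad\text{or}\qquad c_\alpha=\frac{(1-\theta z^{-\kappa})(1+\theta z^{-1})}{1-\theta^2},
\]
the second case occurring when $\theta^2$ is a weight. Put $q_\alpha=z^\kappa$, respectively $q_\alpha=z^{\kappa+1}$. Then $T_\alpha=q_\alpha(1-n_\alpha\partial_\chi)$ is a Demazure--Lusztig operator, with $(T_\alpha-q_\alpha)(T_\alpha+1)=0$. So $\mc H_{\mf s}$ is an affine Hecke algebra with parameters $z^\kappa$, respectively $z^{\kappa\pm1}$, extended by a twisted group algebra of $\Gamma$. Algebras of this kind were attached to Langlands parameters, by generators and relations, in \cite{AMS2}.

\begin{rem}
The localization in part (b) cannot be omitted. For $G=GL_2$ we have $n=1-\theta z^{-2}$, and the endomorphisms of $K_{\xi_0}$ that factor through sums of copies of $K_{\xi_\infty}$ form the ideal $\mc Nn\mc N$. At $z^2=-1$, this ideal annihilates the simple $\mc N$-module with weights $(1,-1)$ and $(-1,1)$.
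\end{rem}

\subsection{Constructible sheaves}\

Let $C$ be arbitrary again, and consider only data with $S=T$. In Section \ref{sec:algebras}, replace $\Lambda$ by $\mc O(\mf t)$ with linear forms in degree $2$, and replace each $1-\chi$ by the differential of $\chi$. This turns $\mc B_{\mf s}$ into a graded algebra $\mathbb B_{\mf s}$, to which we give the zero differential.

\begin{thm}\label{thm:betti}
There is a triangulated equivalence $\mc D^b_H(\mf v_N,\C)\simeq\bigoplus_{\mf s}\Perf(\mathbb B_{\mf s})$, where $\mf s$ runs through the classes of cuspidal data with $S=T$. For $C=1$ one may replace $\mathbb B_{\mf s}$ by the twisted graded Hecke algebra of $\mf s$. So $(*)$ holds for every complex reductive group.
\end{thm}
\begin{proof}
Define $\Delta_{\mf d}$ and $K_\xi$ by the same formulas, with constant sheaves. Since $D=T$, the reduction steps in Lemma \ref{lem:clean} are not needed. Its last two paragraphs apply, with Lemma \ref{lem:criterion}.a in place of goodness.

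The proof of Theorem \ref{thm:hom} then applies in equivariant Borel--Moore homology, with the localization theorem in place of concentration. Gysin maps and affine bundles now introduce even shifts. Each surviving stratum contributes copies of $H_T^*(\pt)[2d](d)$, so the long exact sequences split by parity. Shift each $K_\xi$ so that $i^*K_\xi\cong J$. We obtain
\[
\End^*\Big(\bigoplus\nolimits_{\mf s,\xi}K_{\mf s,\xi}\Big)\cong\prod\nolimits_{\mf s}\mathbb B_{\mf s},
\]
and the part of degree $n$ is pure of weight $n$.

Every irreducible local system on $BF$ is a summand, up to shift, of the direct image of the constant sheaf on $BT$. So the $\Delta_{\mf d}$ supported on any closed union of orbits generate all complexes supported there. This replaces Lemma \ref{lem:cell}. Steps 1 and 3 of the proof of Theorem \ref{thm:gen} now show that the $K_{\mf s,\xi}$ generate $\mc D^b_H(\mf v_N,\C)$.

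For formality we use the purity argument of \cite{CiHo}. Mixed Hodge modules on quotient stacks have six operations at the level of $\infty$-categories \cite{Tub}. So the derived endomorphism algebra of $\bigoplus\mu_!\Q$ is an algebra in the derived category of (ind-)mixed Hodge structures. Deligne's splitting is an exact tensor functor, so after complexification this algebra acquires a weight grading. Cut it down by the idempotents $e_\rho$, which have weight zero. In the resulting algebra, the part of weight $n$ has cohomology only in degree $n$. Truncating that part at degree $n$, for all $n$, gives a subalgebra which is quasi-isomorphic both to the whole algebra and to its cohomology. This proves the first assertion.

For $C=1$, the object $K_{\xi_\infty}$ is a shift of the object $K_N$ of \cite{Sol}. Every simple equivariant perverse sheaf on $\mf g_N$ occurs in some $K_N$ \cite[\S5]{AMS1}. So $K_N$ generates its block. Its derived endomorphism algebra is formal by the above, and its cohomology is the twisted graded Hecke algebra by \cite[Theorem A]{Sol}.
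\end{proof}

\end{document}
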